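\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\theoremstyle{definition}
\newtheorem{conjecture}{Conjecture}
\newcommand{\Z}{\mathbb{Z}}

\title{The Square at the Center of the Sandpile Identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\bf \large Introduction} \\

In the abelian sandpile of Bak et al.\ (\cite{BTW}, 1988), each site of an $n\times n$ grid holds some grains of sand. A site with four or more grains topples, passing one to each of its neighbors, and grains that cross the edge of the grid are lost. Dhar (\cite{Dhar}, 1990) showed that the recurrent states form a finite abelian group under addition followed by toppling. The identity $I_n$ of this group, studied by Creutz (\cite{Creutz}, 1991), is far from being the empty grid. For example,
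$$
I_4=\begin{array}{cccc}2&3&3&2\\3&2&2&3\\3&2&2&3\\2&3&3&2\end{array}
\qquad\qquad
I_5=\begin{array}{ccccc}2&3&2&3&2\\3&2&1&2&3\\2&1&0&1&2\\3&2&1&2&3\\2&3&2&3&2\end{array}
$$
For large $n$ it is a fractal arrangement of periodic patches.

Two regularities stand out in computations, and go back at least to Dhar et al.\ (\cite{DRSV}, 1995). For even $n$, the center of $I_n$ is a solid square of $2$'s whose side is proportional to $n$. For odd $n$, deleting the middle row and column of $I_n$ leaves $I_{n-1}$. To our knowledge neither has been proved; see \cite{CP,HLMPPW} for background. The closest result is that of Le Borgne and Rossin (\cite{LR}, 2002), who showed that the identity of a sufficiently elongated rectangle has a central band of $2$'s. Caracciolo et al.\ (\cite{CPS}, 2008) determined the identity of a directed variant. Pegden and Smart (\cite{PS2}, 2020) showed that patterns appear, apart from defects, wherever the scaling limit is known to be a suitable quadratic, and Melchionna (\cite{Mel}, 2022) described the identity of certain ellipses in this way. These methods need an explicit continuum solution, and they do not exclude defects.

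We prove both statements. The central square has side at least $n/10-7$, and it has no defects.

The method has parallels in Levine's study of the rotor-router model (\cite{Levine}, 2004). In one dimension, Levine finds an exact quadratic invariant, and uses integrality to turn two inequalities into the exact position of the system. In higher dimensions he observes that the function counting visits has bounded Laplacian, and compares it with explicit solutions, though only approximately. Here we subtract an integer-valued quadratic from the function that counts topplings. Integrality forces the remainder either to vanish or to grow quadratically at a definite rate. The bound on the Laplacian, crude as it is, then rules out that rate.

The same argument applies to the sandpile formed from $m$ grains at the origin of $\Z^2$. Its toppled set lies between two discs of radius proportional to $\sqrt m$ \cite{LR,LP}. It has a scaling limit \cite{PS1}, governed by an Apollonian circle packing \cite{LPS}, whose boundary is Lipschitz \cite{AS}. On a background of two grains per site the toppled set is a square \cite{FR}. On the empty background it has long been expected not to be round, as \cite{Levine} mentions in passing, but we know of no proof. We show that it has flat sides.

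In section 1, we recall Dhar's criterion for recurrence and derive a comparison lemma from it.

In section 2, we show that the identity differs from a quadratic by a function with two monotonicity properties. From these we deduce the existence of the central square (Theorem~\ref{square}) and the relation between odd and even grids (Theorem~\ref{cross}).

In section 3, we prove that the single-source sandpile has flat sides of length proportional to its radius, and so does not approach a disc (Theorem~\ref{flat}).

In section 4, we state two questions that our arguments leave open.

\section{\large Preliminaries}

We work on the lattice $\Z^2$ or its translate $(\Z+\frac12)^2$. Two sites are neighbors if they are at distance one, and a path is a sequence of sites in which consecutive terms are neighbors. For a finite set $A$ of sites, $\partial A$ is the set of sites outside $A$ with a neighbor in $A$, and $\deg_A(p)$ is the number of neighbors of $p$ in $A$. The Laplacian is
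$$\Delta f(p)=\sum_{p'\sim p}\bigl(f(p')-f(p)\bigr).$$
The maximum principle says that if $\Delta f\ge0$ on $A$, then $f\le\max_{\partial A}f$ on $A$.

For $k\in\Z$, put $T(k)=k(k+1)/2$ if $k\ge0$ and $T(k)=0$ if $k<0$. The second difference $T(k+1)-2T(k)+T(k-1)$ is $1$ for $k\ge0$ and $0$ for $k<0$.

Call a function $s$ \emph{allowed} on $A$ if every nonempty $B\subset A$ contains a site $p$ with $s(p)\ge\deg_B(p)$. We use two standard facts about the sandpile on a grid $\Lambda$; see \cite{Dhar,HLMPPW}. First, a state $s:\Lambda\to\{0,1,2,3\}$ is recurrent if and only if it is allowed on $\Lambda$. Second, the identity is the unique recurrent state of the form $\Delta v$ with $v$ integer-valued and zero outside $\Lambda$.

The following lemma is a form of the least action principle of Fey et al.\ (\cite{FLP}, 2010).

\begin{lemma}\label{comparison}
Let $A$ be finite, and let $f,g$ be integer-valued functions such that $\Delta f$ is allowed on $A$ and $\Delta g\le3$ on $A$. Suppose that $f\le g$ at every site of $\partial A$ that has a neighbor in $A$ where $f>g$. Then $f\le g$ on $A$.
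\end{lemma}

\begin{proof}
Suppose that the maximum $\mu$ of $f-g$ on $A$ is positive, and let $B\subset A$ be the set where it is attained. Then $f-g\le\mu-1$ on $\partial B$. So for every $p\in B$,
$$\Delta f(p)\le\Delta g(p)-(4-\deg_B(p))\le\deg_B(p)-1,$$
and $\Delta f$ is not allowed.
\end{proof}

\section{\large The identity of the square grid}

\subsection{\normalsize Subtracting a quadratic}

Put $N=(n+1)/2$, and let $\eta=0$ if $n$ is odd and $\eta=\frac12$ if $n$ is even. We center the grid at the origin by taking
$$\Lambda=\{(x,y)\in(\Z+\eta)^2:\ |x|<N,\ |y|<N\}.$$
The site $o=(\eta,\eta)$ is one of those nearest the center. Write $I_n=\Delta v$ on $\Lambda$, with $v$ integer-valued and zero outside $\Lambda$. By the maximum principle, $v$ is unique and $v\le0$. By uniqueness, $v$ has the eight symmetries of the square.

Let $q(x)=T(\lceil|x|\rceil-1)$. Explicitly, $q(x)=|x|(|x|-1)/2$ for odd $n$, and $q(x)=(x^2-\frac14)/2$ for even $n$. In both cases
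\begin{equation}\label{increments}
q(\eta)=0,\qquad q(y+1)-q(y)=y+\eta\quad(y\ge\eta).
\end{equation}
Put $Q(x,y)=q(x)+q(y)$. Then $\nu=\Delta Q$ is the number of nonzero coordinates of $(x,y)$, which is always $2$ when $n$ is even. The function $\nu$ is allowed on every finite set. Indeed, a site $p$ has $4-\nu(p)$ neighbors with a larger value of $|x|+|y|$, so a site of $B$ maximizing $|x|+|y|$ has at most $\nu(p)$ neighbors in $B$.

We will study the integer-valued function
$$\varphi=v-v(o)-Q.$$
It has the symmetries of the square and vanishes at $o$, and $I_n=\nu+\Delta\varphi$ on $\Lambda$. Let $W$ be the wedge of sites with $\eta\le y\le x\le N$. We call its part $x=N$ the \emph{side}. There
\begin{equation}\label{side}
\varphi(N,y)=-v(o)-q(N)-q(y),
\end{equation}
which is nonincreasing in $y$.

\begin{lemma}\label{paths}
Let $A\subset\Lambda$.
\begin{enumerate}
\item[(i)] If $w$ is integer-valued, $\Delta w\le1$ on $A$ and $\varphi\le w$ on $\partial A$, then $\varphi\le w$ on $A$.
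\item[(ii)] If $\kappa\in\Z$ and $\varphi\ge\kappa$ on $\partial A$, then $\varphi\ge\kappa$ on $A$.
\item[(iii)] Every $p\in W$ is joined to the side by a path in $W$ on which $\varphi\ge\varphi(p)$, and by a path in $W$ on which $\varphi\le\varphi(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply Lemma~\ref{comparison} with $f=v-v(o)$ and $g=Q+w$. For (ii), apply it with $f=Q+\kappa$ and $g=v-v(o)$.

In (iii) we may assume $p\in\Lambda$. Let $A$ be the connected component of $p$ in $\Lambda\cap\{\varphi\ge\varphi(p)\}$. By (i) with the constant $w=\varphi(p)-1$, some site of $\partial A$ has $\varphi\ge\varphi(p)$, and this site must lie outside $\Lambda$. So a path on which $\varphi\ge\varphi(p)$ joins $p$ to $\partial\Lambda$. Fold it into $W$ by the map
$$(x,y)\mapsto\bigl(\max(|x|,|y|),\ \min(|x|,|y|)\bigr),$$
which preserves $\varphi$ and takes neighbors to neighbors or to a single site. The second path is obtained in the same way from (ii).
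\end{proof}

\subsection{\normalsize Monotonicity}

The \emph{staircase} is the path
$$(\eta,\eta),\ (\eta+1,\eta),\ (\eta+1,\eta+1),\ (\eta+2,\eta+1),\ \dots,\ (N,N-1).$$

\begin{lemma}\label{staircase}
The function $\varphi$ is nonincreasing along the staircase. In particular $\varphi(t,t)\le0$ for $\eta\le t<N$.
\end{lemma}

\begin{proof}
Suppose that $p$ precedes $p'$ on the staircase and $\varphi(p)<\varphi(p')$. By Lemma~\ref{paths}(iii), there are paths $\gamma$ and $\gamma'$ in $W$ from $p$ and $p'$ to the side, with $\varphi\le\varphi(p)$ on $\gamma$ and $\varphi\ge\varphi(p')$ on $\gamma'$. They have no site in common. By (\ref{side}), $\gamma$ ends strictly above $\gamma'$.

Draw both paths in the closed triangle with vertices $o$, $(N,N)$ and $(N,\eta)$. If one of them starts at a site $(t+1,t)$, extend it by a straight segment to the point $(t+\frac12,t+\frac12)$. The resulting curves are still disjoint, and both start on the diagonal. Going up the diagonal and then down the side, we meet in turn the start of $\gamma$, the start of $\gamma'$, the end of $\gamma$ and the end of $\gamma'$. But two curves in a triangle whose endpoints alternate around its boundary must intersect.
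\end{proof}

The next lemma compares $v$ with its own translate.

\begin{lemma}\label{columns}
We have
\begin{enumerate}
\item[(i)] $\varphi(x,y+1)\le\varphi(x,y)$ for $\eta\le y<x<N$;
\item[(ii)] $v(x,y)\le v(x,y+1)$ for $|x|<N$ and $\eta\le y<N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $A=\{\eta\le y<x<N\}$, let $f(x,y)=v(x,y+1)-(y+\eta)$, and let $g=v$. On $A$ we have $\Delta f(x,y)=I_n(x,y+1)$, so $\Delta f$ is allowed. By (\ref{increments}), the difference $D=f-g$ equals $\varphi(x,y+1)-\varphi(x,y)$ whenever $y\ge\eta$.

The set $\partial A$ has three parts. On the diagonal,
$$D(t,t)=\varphi(t+1,t)-\varphi(t,t)\le0$$
by symmetry and Lemma~\ref{staircase}. On the side, $D(N,y)=-(y+\eta)\le0$. The third part lies in the row $y=\eta-1$, where we use $v(x,-y)=v(x,y)$. If $n$ is even, then $D(x,-\frac12)=0$. If $n$ is odd, then $D(x,-1)=1-D(x,0)$, which is at most zero whenever $D(x,0)>0$. So Lemma~\ref{comparison} applies, and $D\le0$ on $A$.

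(ii) The case $y=N-1$ holds because $v\le0$. For the rest, let
$$A=\{|x|<N,\ \eta\le y\le N-2\},$$
and take $f=v$ and $g(x,y)=v(x,y+1)$. The difference $D=f-g$ is zero for $|x|=N$, and is at most zero for $y=N-1$. In the row $y=\eta-1$ we have $D(x,-\frac12)=0$ or $D(x,-1)=-D(x,0)$, according to the parity of $n$. Lemma~\ref{comparison} again gives $D\le0$ on $A$.
\end{proof}

\subsection{\normalsize The central square}

We need one estimate from potential theory. It uses only the bound $I_n\le3$, and what matters is that its constant is less than $1$.

\begin{lemma}\label{depth}
$-v(o)\le\frac9{10}N^2$.
\end{lemma}

\begin{proof}
The polynomial $x^4-6x^2y^2+y^4-x^2-y^2$ has discrete Laplacian zero. Hence
$$P(x,y)=\frac34(x^2+y^2)+\frac{3}{20N^2}\left(x^4-6x^2y^2+y^4-x^2-y^2\right)$$
satisfies $\Delta P=3$, and $\Delta(P-v)\ge0$ on $\Lambda$. For $|y|\le N$ we have $y^4\le N^2y^2$, so
$$P(N,y)\le\frac34(N^2+y^2)+\frac3{20}(N^2-5y^2)=\frac9{10}N^2.$$
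By symmetry this bound holds on all of $\partial\Lambda$, where $v=0$. The maximum principle gives $P(o)-v(o)\le\frac9{10}N^2$. Finally, $P(o)$ is $0$ for odd $n$ and $\frac38-\frac9{80N^2}>0$ for even $n$.
\end{proof}

\begin{theorem}\label{square}
Let $(x,y)\in\Lambda$ satisfy
$$\max(|x|,|y|)\le\frac{n+1}{20}-3.$$
Then $I_n(x,y)$ is the number of nonzero coordinates of $(x,y)$. Thus for even $n$, the identity equals $2$ throughout a central square of side at least $n/10-7$. For odd $n$ the same holds, except that the middle row and column of the square equal $1$ and the center equals $0$.
\end{theorem}

\begin{proof}
There is nothing to prove unless $N\ge30$. Let $h=\lceil9N/10\rceil$ and $r=N-h$, so that $r\in\Z+\eta$ and $r>N/10-1\ge2$. Since $q(N)\ge N(N-1)/2$, equation (\ref{side}) and Lemma~\ref{depth} give
\begin{equation}\label{room}
\varphi(N,y)\le\frac25N^2+\frac N2\le\frac{81}{200}N^2+\frac9{20}N\le T(h)\qquad(|y|\le N).
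\end{equation}

We first bound $\varphi$ from above. Let $S=\{|y|<x<N\}$ and $w(x,y)=T(x-r)$, so that $\Delta w\le1$. A site of $\partial S$ lies either on a diagonal $|y|=x<N$, where $\varphi\le0\le w$ by Lemma~\ref{staircase}, or on the line $x=N$, where $\varphi\le w$ by (\ref{room}). By Lemma~\ref{paths}(i), $\varphi\le w$ on $S$. Therefore
\begin{equation}\label{upper}
\varphi(x,y)\le0\qquad\text{for }|y|\le x\le r.
\end{equation}

Next we show that $\varphi(z,z)=0$ for $z=r-2$. If not, then Lemma~\ref{staircase} gives $\varphi(z,z)\le-1$ and $\varphi(z+1,z+1)\le-1$. Let $A$ be the set of sites of $S$ in the columns $x=z$ and $x=z+1$. Let $w$ now be $-1$ on these two columns and $0$ elsewhere, so that $\Delta w=1$ on $A$. The sites of $\partial A$ in these two columns lie on the diagonals, where $\varphi\le-1$. The other sites of $\partial A$ lie in the columns $z-1$ and $z+2$ and are covered by (\ref{upper}). Thus $\varphi\le w$ on $\partial A$, and Lemma~\ref{paths}(i) gives $\varphi\le-1$ on $A$.

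It follows that $\varphi\le-1$ at every site of $W$ in column $z$. But by Lemma~\ref{paths}(iii), some path in $W$ on which $\varphi\ge0$ joins $o$ to the side, and it must meet this column. This contradiction shows that $\varphi(z,z)=0$.

By Lemma~\ref{staircase}, $\varphi(x,x)=0$ for $\eta\le x\le r-2$. By Lemma~\ref{columns}(i), $\varphi(x,y)\ge0$ for $\eta\le y\le x\le r-2$. Together with (\ref{upper}) and symmetry, this shows that $\varphi$ vanishes on the square $\max(|x|,|y|)\le r-2$. Hence $I_n=\nu+\Delta\varphi=\nu$ at every site with $\max(|x|,|y|)<r-2$. Since $r-2>N/10-3$, the theorem follows.
\end{proof}

\subsection{\normalsize Odd and even grids}

\begin{theorem}\label{cross}
For every $l\ge1$, deleting the middle row and the middle column of $I_{2l+1}$ gives $I_{2l}$.
\end{theorem}

\begin{proof}
Write $I_{2l+1}=\Delta v$ and $I_{2l}=\Delta\hat v$ as above. For the odd grid $q(0)=q(1)$, so the two parts of Lemma~\ref{columns} give $v(x,1)=v(x,0)$ for $0<x<N$. The same holds for $x=0$, using Lemma~\ref{staircase} and symmetry in place of part (i). Thus the three middle rows of $v$ coincide, and so do its three middle columns.

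Let $v^-$ be the function on $(\Z+\frac12)^2$ obtained from $v$ by deleting the middle row and column and closing the gaps. Each remaining site has the same neighboring values as before. So on the even grid, $\Delta v^-$ is $I_{2l+1}$ with its middle row and column deleted, and it suffices to prove $v^-=\hat v$. Since $\Delta v^-\le3$ on the grid and both functions vanish outside it, Lemma~\ref{comparison} gives $\hat v\le v^-$.

For the reverse inequality, note that the two middle rows of $\hat v$ coincide by symmetry. Insert a third copy between them, and then do the same for the columns, obtaining a function $v^+$ on $\Z^2$. At the sites of the odd grid off the axes, $\Delta v^+$ takes the values of $I_{2l}$. At the origin it is zero. For $0<|x|\le l$,
$$\Delta v^+(x,0)=\Delta v^+(x,1)-\bigl(v^+(x,2)-v^+(x,1)\bigr)\le3,$$
by Lemma~\ref{columns}(ii) for $\hat v$. The other axis is symmetric. Lemma~\ref{comparison} now gives $v\le v^+$, and deleting the middle row and column gives $v^-\le\hat v$.
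\end{proof}

\section{\large The single-source sandpile}

\subsection{\normalsize Growth along the axis}

Place $m\ge4$ grains at the origin of $\Z^2$, leave the other sites empty, and topple until every site has at most three grains. Let $u(p)$ be the number of times $p$ topples. The function $u$ has finite support and the symmetries of the square, and the final state is $m\delta_0+\Delta u$. In particular $\Delta u\le3$ everywhere.

The least action principle \cite{FLP} states that if $w$ takes nonnegative integer values and
\begin{equation}\label{stabilizing}
m\delta_0+\Delta w\le3,
\end{equation}
then $u\le w$. Indeed, at the first moment when some site $p$ was about to topple more than $w(p)$ times, it would hold at most three grains. In both of our applications $w\le u$ by construction. Then (\ref{stabilizing}) is automatic wherever $w=u$, and needs checking only where $w<u$.

The following monotonicity is known (cf.\ \cite{AS}); we include the short proof.

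\begin{lemma}\label{axis}
$u(x,y)\le u(x,0)$ for all $x$ and $y$.
\end{lemma}

\begin{proof}
Fix an integer $t\ge0$, and let $\rho(x,y)=(x,2t+1-y)$. Put $w=\min(u,u\circ\rho)$ for $y>t$ and $w=u$ for $y\le t$. Suppose $w(p)<u(p)$. Then $p$ lies above row $t$, so it is not the origin, and $w(p)=u(\rho p)$. Every neighbor $p'$ of $p$ satisfies $w(p')\le u(\rho p')$. This holds by definition if $p'$ lies above row $t$, and otherwise $p'=\rho p$ and it is the inequality $u(\rho p)<u(p)$. Hence $\Delta w(p)\le\Delta u(\rho p)\le3$.

So $w$ satisfies (\ref{stabilizing}), and $u\le w$. This gives $u(x,t+1)\le u(x,t)$. Negative $y$ follow by symmetry.
\end{proof}

Let $R$ be the largest first coordinate of a site that topples, and put $L=R+1$. By Lemma~\ref{axis}, $u(R,0)\ge1$. All the grains end in $[-L,L]^2$, so $3(2L+1)^2\ge m$.

We measure distance inward from the line $x=L$ by $k=L-x$, and set
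$$\psi(k,y)=3T(k-1)-u(L-k,y)\qquad(k\ge0).$$
This function is integer-valued, and
\begin{equation}\label{psi}
\Delta\psi\ge0\ \text{ for }k\ge1,\qquad\psi(0,y)=0,\qquad\psi(k,y)\le\tfrac32k^2.
\end{equation}

\begin{lemma}\label{leg}
$\psi(k,0)\le0$ for $0\le k\le L$.
\end{lemma}

\begin{proof}
Suppose $\psi(K,0)>0$, so that $2\le K\le L$. We have $u\le3T(k-1)$ on the whole column $k=K$ by Lemma~\ref{axis}, and also on the column $k=0$. Put $w=\min(u,3T(k-1))$ on the strip $0<k<K$, and $w=u$ elsewhere. The strip does not contain the origin. At a site where $w<u$, we have $w=3T(k-1)$, while $w\le3T(k-1)$ at all four neighbors; so $\Delta w\le3$ there. Hence $u\le w$. But $w(R,0)=0<u(R,0)$.
\end{proof}

\subsection{\normalsize Two quadratic bounds}

For $0\le j\le L$, let
$$M(j)=\max\{\psi(k,y):\ k\ge0,\ y\ge0,\ k+y=j\}.$$
This is a nonnegative integer, since $\psi(0,j)=0$. Our first bound says that once $M$ is positive, integrality makes it grow. It is an elementary counterpart of a piece of the cone structure found in \cite{LPS}.

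\begin{lemma}\label{growth}
If $j_0$ is the least index with $M(j_0)>0$, then $M(j)\ge(j-j_0)^2/4$ for $j_0\le j\le L$.
\end{lemma}

\begin{proof}
Write $\delta(j)=M(j+1)-2M(j)+M(j-1)$. Suppose that $j<L$ and $M(j)>0$. By (\ref{psi}) and Lemma~\ref{leg}, any site attaining $M(j)$ has $k,y\ge1$. Since $\Delta\psi\ge0$ there,
$$4M(j)\le2M(j-1)+2M(j+1).$$
Thus $\delta(j)\ge0$. If $\delta(j)=0$, then all four neighbors of the site attain the maxima on their own diagonals. By induction, $M$ is strictly increasing from $j_0-1$ on, and these conclusions hold for all $j_0\le j<L$.

We claim that $\delta(j)$ and $\delta(j+1)$ cannot both vanish for $j_0\le j\le L-2$. Suppose they do, and let $(k,y)$ attain $M(j)$ with $k$ as large as possible. Then $(k+1,y)$ attains $M(j+1)$, so $(k+1,y-1)$ attains $M(j)$. This contradicts the choice of $k$.

As the $\delta(j)$ are integers, it follows that
$$M(j_0+i)-M(j_0+i-1)\ge1+\lfloor i/2\rfloor\ge(i+1)/2\qquad(0\le i\le L-j_0).$$
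Summing over $i$ proves the lemma.
\end{proof}

Our second bound comes from the maximum principle, and its leading coefficient is smaller than $\frac14$.

\begin{lemma}\label{decay}
For $0\le j<L$,
$$M(j)\le\frac{15}{64}j^2+\frac{48(j+1)^3}{L}.$$
\end{lemma}

\begin{proof}
The cubic $C(k,y)=3k^2y-y^3+\frac1{12}(k^3-3ky^2)$ has discrete Laplacian zero, and $C(k,y)\le(k+y)^3$ for $k,y\ge0$. The function $t\mapsto C(1,t)$ is concave for $t\ge0$. It equals $\frac1{12}$ at $t=0$, and exceeds $0.14$ at $t=\frac85$. Hence
\begin{equation}\label{cubic}
C(k,y)\ge k^3/12\qquad\text{when }0\le5y\le8k.
\end{equation}
By (\ref{psi}) and Lemma~\ref{leg}, for $k,y\ge0$ with $k+y\le L$ we have
\begin{equation}\label{edges}
\psi(k,y)\le\tfrac{15}{16}ky\qquad\text{when }y=0\text{ or }5y\ge8k.
\end{equation}

Let $A=\{(k,y):\ y\ge1,\ 5y<8k,\ k+y<L\}$, and consider the harmonic function
$$H(k,y)=\frac{15}{16}ky+\frac{48}{L}\,C(k+1,y).$$
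Every site of $\partial A$ satisfies $k\ge0$, $k+y\le L$ and $0\le5y<8(k+1)$. So $C(k+1,y)\ge(k+1)^3/12$ there, by (\ref{cubic}). Such a site is either covered by (\ref{edges}) or has $k+y=L$. In the latter case $L<\frac{13}5(k+1)$, and
$$H(k,y)\ge\frac{4(k+1)^3}{L}>\frac{20}{13}(k+1)^2>\frac32k^2\ge\psi(k,y).$$
Thus $\psi\le H$ on $\partial A$, and by the maximum principle $\psi\le H$ on $A$.

Each site with $k,y\ge0$ and $k+y=j$ either lies in $A$ or is covered by (\ref{edges}). The lemma follows from $ky\le j^2/4$ and $C(k+1,y)\le(j+1)^3$.
\end{proof}

\subsection{\normalsize Flat sides}

\begin{theorem}\label{flat}
Let $c=10^{-6}$. For every $m\ge4$,
$$u(x,y)\ge3T(R-x)\qquad\text{whenever }x\le L\text{ and }(L-x)+|y|\le cL.$$
In particular, every site $(R-1,y)$ with $|y|\le cL-2$ topples, although no site with $x>R$ does. If $r_{\rm out}$ is the largest norm of a site that topples and $r_{\rm in}$ is the smallest norm of a site that does not, then
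$$\liminf_{m\to\infty}\frac{r_{\rm out}}{r_{\rm in}}\ge\sqrt{1+c^2}>1.$$
\end{theorem}

\begin{proof}
By symmetry in $y$, the first assertion says that $M(j)=0$ for $j\le cL$. Let $j_0$ be the least index with $M(j_0)>0$, if there is one. Since $\psi\le0$ when $k\le1$ or $y=0$, we have $j_0\ge3$. Put $j=100j_0$. If $j\ge L$, then $j_0>cL$. Otherwise Lemmas~\ref{growth} and~\ref{decay} give
$$\frac{0.99^2}{4}\,j^2\le\frac{15}{64}j^2+\frac{48(j+1)^3}{L}\le\frac{15}{64}j^2+\frac{49j^3}{L}.$$
As $0.99^2/4-15/64>0.01$, we obtain $j>L/4900$, and again $j_0>cL$.

The second assertion is the case $x=R-1$ of the first. For the third, $r_{\rm in}\le L$, while $r_{\rm out}^2\ge(L-2)^2+(cL-3)^2$ for large $L$; and $L\to\infty$ as $m\to\infty$.
\end{proof}

\begin{remark}
The theorem fills a triangle of area proportional to $L^2$ with toppled sites, and the base of this triangle lies along a supporting line of the toppled set. So the toppled set does not approach a disc in area either. The constant $c$ has not been optimized.
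\end{remark}

\section{\large Conjectures}

\subsection{\normalsize The size of the square}

Let $\sigma_n$ be the side of the largest centered square on which $I_n=\nu$. Theorem~\ref{square} gives $\liminf\sigma_n/n\ge\frac1{10}$. Published pictures of the identity show a square several times larger. One source of loss is Lemma~\ref{depth}, which treats every site as if it held three grains.

\begin{conjecture}
The ratio $\sigma_n/n$ converges as $n\to\infty$.
\end{conjecture}

Finding the limit would seem to require an explicit description of the patches that meet at the corners of the square.

\subsection{\normalsize Higher dimensions}

Both of our arguments use the plane. Lemma~\ref{staircase} rests on the crossing of two paths. Lemma~\ref{decay} uses the coordinate axis as part of the boundary of a region, and in three or more dimensions a line is too thin for this purpose. The proofs of Lemmas~\ref{axis} and~\ref{leg}, on the other hand, work in $\Z^d$ with $2d-1$ in place of $3$, which suggests the following.

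\begin{conjecture}
For every $d\ge3$, the limit shape of the single-source sandpile in $\Z^d$ has a facet of dimension $d-1$ perpendicular to each coordinate axis.
\end{conjecture}

\end{document}
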